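\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{deff}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bN}{\mathbb N}
\newcommand{\bS}{\mathbb S}
\newcommand{\bT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Spin}{\Omega^{\mathrm{Spin}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}

\title{Gromov's compactness question for scalar curvature in dimension four}
\author{Claude}
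\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gromov asked whether an open manifold has a complete metric of uniformly positive scalar curvature whenever each of its compact subsets has such a metric with an arbitrarily wide margin. First, we show that the answer is negative in dimension four, even for contractible manifolds. Next, we construct simply connected $4$-manifolds on which such a metric exists exactly when a prescribed infinite system of linear equations has an integer solution. It follows that Gromov's condition cannot be repaired: no Borel condition on the stages of an exhaustion characterizes the open $4$-manifolds that have such a metric.
\end{abstract}
\maketitle

\section{Introduction}

In dimension three, uniformly positive scalar curvature on an open manifold\footnote{Manifolds are smooth. An open manifold is connected, non-compact, and without boundary.} can be recognized one compact piece at a time. By work of Gromov \cite{GroFour} and Wang \cite{Wang}, an open orientable $3$-manifold has a complete metric with scalar curvature $R\geq1$ exactly when it is a possibly infinite connected sum of spherical space forms and copies of $\bS^2\times\bS^1$ (see also \cite{BBM,CWY10}).

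Gromov \cite{GroFour} proposed a principle of this kind in all dimensions. Following the formulation in \cite{WXY}, we consider this condition on an open manifold $M$.
\begin{enumerate}[label=(G)]
\item For each compact $V\subset M$ and each $r>0$, there is a possibly incomplete metric on $M$ with $R\geq1$ in which the closed $r$-neighborhood of $V$ is compact.\label{G}
\end{enumerate}
A complete metric with $R\geq 1$ serves for all $V$ and $r$ at once. This leads to two questions.
\begin{enumerate}[label=\Roman*.]
\item (Gromov's compactness question.) Does \ref{G} imply that $M$ has a complete metric of uniformly positive scalar curvature?
\item If not, is the existence of such a metric equivalent to some other condition on the compact pieces of $M$?
\end{enumerate}

Weinberger, Xie, and Yu \cite{WXY} answered Question I negatively in high dimensions. Their examples come from high-dimensional surgery, and are detected by a $\varprojlim^1$ invariant in index theory that goes back to Chang, Weinberger, and Yu \cite{CWY20}. To our knowledge, Question I has remained open in dimension four and for contractible manifolds. One example settles both cases.

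\begin{mainthm}\label{A}
There is a contractible open $4$-manifold that satisfies \emph{\ref{G}} and has no complete metric of uniformly positive scalar curvature. It is an increasing union of copies of $\bS^2\times D^2$.
\end{mainthm}

Next, we turn to Question II. By a \emph{system} $\cA$ we mean a sequence of finitely generated free abelian groups $A_j$, homomorphisms $\varphi_j:A_{j+1}\to A_j$, and elements $a_j\in A_j$, for $j\geq0$. We call $\cA$ \emph{solvable} if there are $x_j\in A_j$ with
\begin{equation}\label{system}
x_j-\varphi_j(x_{j+1})=a_j\qquad\text{for all }j\geq0.
\end{equation}
Equivalently, $(a_j)$ vanishes in $\varprojlim^1A_j$. Any finite number of these equations can always be solved.

\begin{mainthm}\label{B}
To every system $\cA$ one can assign a simply connected, one-ended, spin $4$-manifold $M(\cA)$ with a compact exhaustion $\Omega_0\subset\Omega_1\subset\cdots$ such that:
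\begin{enumerate}[label=\emph{(\roman*)}]
\item the nested sequence $\Omega_0\subset\dots\subset\Omega_j$ depends only on the terms of $\cA$ of index at most $j$;
\item $M(\cA)$ satisfies \emph{\ref{G}};
\item $M(\cA)$ has a complete metric of uniformly positive scalar curvature if and only if $\cA$ is solvable.
\end{enumerate}
\end{mainthm}

For instance, let $A_j=\bZ$ and let each $\varphi_j$ be multiplication by $3$. The metric exists if all $a_j=2$, and it does not exist if all $a_j=1$.

To make Question II precise, call a condition on manifolds with a compact exhaustion \emph{finitary} if, for some $j$, it depends only on the diffeomorphism type of $\Omega_0\subset\dots\subset\Omega_j$. We place no restriction on how it depends on this type. Call a condition \emph{Borel} if it belongs to the smallest class that contains the finitary conditions and is closed under negation and countable conjunction. Thus any statement of the form ``for every $i$ there is a $j$ such that the pair $(\Omega_j,\Omega_i)$ has a given property'' is Borel, and so is any statement with more alternations of quantifiers.

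\begin{maincor}\label{C}
No Borel condition is equivalent to the existence of a complete metric of uniformly positive scalar curvature. This remains true among simply connected, one-ended, spin $4$-manifolds that satisfy \emph{\ref{G}}.
\end{maincor}

\begin{remark}\label{products}
The proofs give slightly more. In the non-existence statements, it is enough that the scalar curvature be uniformly positive outside a compact set. Moreover, \emph{\ref{G}} and the existence and non-existence statements all hold for the products with $\bT^k$, $k\leq3$. Hence both questions also have negative answers in dimensions five, six, and seven. We make no claim about complete metrics whose scalar curvature is positive but not uniformly so.
\end{remark}

\subsection{Earlier work on open manifolds}
Chodosh, M\'aximo, and Mukherjee \cite{CMM} proved that a compact contractible $4$-manifold is homeomorphic to the disk if its interior has a complete metric with $R\geq1$. Sweeney \cite{Sweeney} proved a five-dimensional counterpart under a connectivity hypothesis. His proof uses a $\mu$-bubble to replace a cross-section of the end by a hypersurface of positive scalar curvature in the same homology class. A classification theorem restricts this hypersurface, and algebraic topology carries the restriction back to the end. Recent work treats the interiors of general compact manifolds \cite{Chen}, and upgrades a given complete metric of positive scalar curvature to a uniformly positive one under further hypotheses \cite{Das,WZ}.

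Our obstruction uses $\mu$-bubbles, as do \cite{CMM,Sweeney}. The ends of our examples have cross-sections of positive scalar curvature, so the topology of a single cross-section gives no contradiction. We therefore take non-compact $\mu$-bubbles in infinite cyclic covers, as Chodosh and Li \cite{CL} did, and keep track of their classes in \emph{locally finite} homology. Two steps produce a surface, and the classification theorem that we need is Gauss--Bonnet. The idea of looking for a $\varprojlim^1$ obstruction is due to \cite{CWY20,WXY}. For the existence half of Theorem \ref{B}, Kreck's stable classification \cite{Kreck} takes the place of high-dimensional surgery.

\bigskip

Section \ref{prelims} contains the topological constructions and the results on $\mu$-bubbles. Section \ref{proofs} contains the proofs of Theorem \ref{A}, Theorem \ref{B}, and Corollary \ref{C}.

\section{Preliminaries}\label{prelims}

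\subsection{Topology}
We begin with the knot behind Theorem \ref{A}.

\begin{prop}\label{knot}
There are a smoothly embedded $2$-sphere $K\subset\bS^4$, a closed oriented $4$-manifold $Z$ finitely covered by $\bT^4$, and disjoint circles $\gamma^-,\gamma^+\subset Z$ such that:
\begin{enumerate}[label=\emph{(\alph*)}]
\item the exterior of $\gamma^-$ in $Z$ is diffeomorphic to the exterior of $K$ in $\bS^4$;
\item both circles have infinite order in $\pi_1(Z)$;
\item $\gamma^+$ is null-homologous in the exterior of $\gamma^-$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $K$ be the $3$-twist spin of the figure-eight knot. Let $L$ be the $3$-fold cyclic cover of $\bS^3$ branched over that knot, and let $\tau$ generate the covering group. By Zeeman \cite{Zeeman}, the exterior of $K$ is the mapping torus of $\tau$ on $L$ minus an invariant ball about a fixed point. Let $Z$ be the mapping torus of $\tau$ on $L$, and let $\gamma^-$ be the section through the fixed point. This gives (a).

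The manifold $L$ is the flat Hantzsche--Wendt manifold \cite{Zimmermann}. Hence $Z$ is finitely covered by $L\times\bS^1$, and so by $\bT^4$. Let $\gamma^+$ be an essential circle in a fiber. Since $\pi_1(L)$ is torsion-free and injects into $\pi_1(Z)$, we get (b). The first homology of the knot exterior is $\bZ$, so the fibration maps it isomorphically onto $H_1(\bS^1)$. This gives (c).
\end{proof}

For a one-ended oriented $4$-manifold $M$, let $M^\sharp$ be the connected sum of $M$ with a copy of $\bS^2\times\bS^2$ at each point of an infinite closed discrete set.

\begin{lemma}\label{sharp}
The diffeomorphism type of $M^\sharp$ does not depend on the discrete set. In particular, $(M^\sharp)^\sharp\cong M^\sharp$.
\end{lemma}
\begin{proof}
It suffices to compare two disjoint sets $\{p_i\}$ and $\{q_i\}$. As $M$ has one end, we can join $p_i$ to $q_i$ by a locally finite family of arcs. By general position, the arcs may be taken embedded and disjoint. Push a small disk at $p_i$ along the $i$-th arc to a small disk at $q_i$, for all $i$ at once.
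\end{proof}

The manifolds in Theorem \ref{B} are assembled from the following pieces. For each finitely generated free abelian group $G$, let $H_G$ be the boundary connected sum of $\operatorname{rank}G$ copies of $\bS^1\times D^3$, with $H_0=D^4$. Fix an orientation, a spin structure, and an identification $H_1(H_G;\bZ)=G$. Put $Y_G=\partial H_G$.

\begin{deff}
Let $\Phi:G'\to G$ be a homomorphism of such groups. A \emph{$\Phi$-block} is a closed connected spin $4$-manifold $P$ with an identification $\pi_1(P)=G$ and disjoint embeddings
\[
i:H_G\to P,\qquad o:-H_{G'}\to P.
\]
The embeddings must preserve orientations and spin structures, and induce $\mathrm{id}_G$ and $\Phi$ on first homology. We write $[P]\in\Spin_4(BG)$ for the bordism class of $P$. We write $W(P)$ for the cobordism from $Y_G$ to $Y_{G'}$ obtained by deleting the interiors of the two images.
\end{deff}

If $P'$ is a $\Phi'$-block with $\Phi':G''\to G'$, we form $P\circ P'$ by deleting the interiors of $o(H_{G'})\subset P$ and $i(H_{G'})\subset P'$ and gluing along $Y_{G'}$. Two $\Phi$-blocks are \emph{stably equivalent} if, after taking connected sums with finitely many copies of $\bS^2\times\bS^2$, they are related by a diffeomorphism that commutes with $i$ and $o$.

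\begin{lemma}\label{blocks}
\begin{enumerate}[label=\emph{(\alph*)}]
\item $P\circ P'$ is a $\Phi\Phi'$-block, and $[P\circ P']=[P]+\Phi_*[P']$.
\item Every element of $\Spin_4(BG)$ is the class of a $\Phi$-block.
\item Two $\Phi$-blocks with the same class are stably equivalent.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Deleting a neighborhood of a graph does not change the fundamental group of a $4$-manifold. So $\pi_1(P\circ P')$ is the pushout of $G\leftarrow\pi_1(Y_{G'})\to G'$. The right arrow is onto and the left one factors through it, so the pushout is $G$. Attaching $H_{G'}\times[0,1]$ to $(P\sqcup P')\times[0,1]$ gives a spin bordism over $BG$ from $P\sqcup P'$ to $P\circ P'$.

(b) Spin surgeries on $0$- and $1$-spheres make a representative connected, with fundamental group $G$. Embed the core graphs of $H_G$ and $H_{G'}$ disjointly in the required homotopy classes. Each $1$-handle has two framings, and they induce different spin structures. Choose the correct one for each handle.

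(c) We use the following theorem of Kreck \cite[Theorem 2]{Kreck}. Suppose two closed connected spin $4$-manifolds, with fundamental groups identified with $G$, have the same class in $\Spin_4(BG)$. Then they become diffeomorphic after connected sums with copies of $\bS^2\times\bS^2$, by a diffeomorphism that respects the spin structures and the identifications.

Under such a diffeomorphism the two pairs of core graphs are homotopic. They are therefore isotopic, by general position in dimension four. The framings of the $1$-handles agree because the spin structures do. Isotopy extension finishes the proof.
\end{proof}

Given a sequence of composable blocks $P_{-1},P_0,P_1,\dots$ with $\pi_1(P_{-1})=0$, its \emph{chain} is the open manifold
\[
D^4\cup W(P_{-1})\cup W(P_0)\cup W(P_1)\cup\cdots.
\]
A chain is spin and has one end. By Lemma \ref{blocks}(a), it is simply connected. Lemma \ref{sharp} gives the following rule:
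\begin{equation}\label{rule}
\text{if $M$ and $N$ are chains of termwise stably equivalent blocks, then }M^\sharp\cong N^\sharp.
\end{equation}

Lastly, we encode trees in systems. A \emph{tree} is a nonempty set $T$ of finite sequences in $\bN=\{0,1,\dots\}$ that is closed under taking initial segments. A \emph{branch} of $T$ is an infinite sequence all of whose finite initial segments lie in $T$.

\begin{lemma}\label{trees}
To each tree $T$ one can assign a system $\cA_T$ that is solvable if and only if $T$ has a branch. For each $j$, the terms of $\cA_T$ of index at most $j$ depend only on which members of a fixed finite set of sequences belong to $T$.
\end{lemma}
\begin{proof}
Consider words $s=(d_0;(d_1,p_1),\dots,(d_m,p_m))$ with $m\geq0$, $d_i\in\bN$, and $p_i\in\{2,3\}$. Write $\sigma(s)=(d_1,\dots,d_m)$, and let $s*(d,p)$ be $s$ with $(d,p)$ appended. Put $\epsilon_s=1$ if $\sigma(s)\in T$ and $\epsilon_s=0$ otherwise. Take integer unknowns $t_d$, $v_s$, $w_{s,p,d}$ and the equations
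\begin{align*}
t_d&=3t_{d+1}+v_{(d)}+1,\\
v_s&=\epsilon_s\,(w_{s,2,0}+w_{s,3,0}),\\
w_{s,p,d}&=p\,w_{s,p,d+1}+v_{s*(d,p)}.
\end{align*}
Each unknown is the left side of exactly one equation. Call the two unknowns on the right side its children. This arranges all the unknowns in a binary tree with root $t_0$, independently of $T$. Let $A_j=\bZ^{2^j}$ record the unknowns at depth $j$. The equations then take the form \eqref{system}, and the claim about dependence on $T$ is clear.

Suppose there is a solution. If all $v_{(d)}$ vanished, the odd number $2t_0+1=3^d(2t_d+1)$ would be divisible by every power of $3$. So some $v_s$ is nonzero. Whenever $v_s\neq0$, we have $\sigma(s)\in T$ and $w_{s,p,0}\neq0$ for some $p$. As $w_{s,p,0}$ is not divisible by every power of $p$, some $v_{s*(d,p)}$ is nonzero. Repeating this step produces a branch.

Conversely, let $(e_1,e_2,\dots)$ be a branch. Set $t_d=0$ and $v_{(d)}=-1$ for all $d$. Suppose $v_s$ has been assigned, where $\sigma(s)=(e_1,\dots,e_m)$, and put $e=e_{m+1}$. Choose integers $n_2,n_3$ with $v_s=2^en_2+3^en_3$. For $p\in\{2,3\}$, set $v_{s*(e,p)}=n_p$, and set $w_{s,p,d}=p^{e-d}n_p$ for $d\leq e$. Continue inductively, and give the value zero to every unknown that is never assigned. This is a solution.
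\end{proof}

\subsection{Riemannian Geometry}
A metric on a compact manifold is \emph{collared} if it has positive scalar curvature and is a product near the boundary. We use the surgery theorem of Gromov--Lawson \cite{GL} and Schoen--Yau \cite{SY}: positive scalar curvature persists under surgery of codimension at least three, with the metric unchanged away from the surgery. We also use that each $H_G$ has a collared metric \cite{Carr,Gajer}. Fix one, and let $h_G$ be the metric that it induces on $Y_G$.

\begin{lemma}\label{zero}
For each $\Phi:G'\to G$ there is a $\Phi$-block $P$ with $[P]=0$ such that $W(P)$ has a collared metric inducing $h_G$ and $h_{G'}$ on the boundary. If $N$ is a chain of such blocks, then $N^\sharp$ has a complete metric with $R\geq1$.
\end{lemma}
\begin{proof}
Start with the disjoint union of the doubles of $H_G$ and $H_{G'}$, mapped to $BG$ by means of $\mathrm{id}_G$ and $\Phi$. It is null-bordant. Use one half of each double as the image of $i$ or $o$. In the interiors of the other two halves, perform a connected sum, and then spin surgeries on finitely many circles so that the fundamental group becomes $G$. These surgeries have codimension at least three, which proves the first claim.

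For the second, add one copy of $\bS^2\times\bS^2$ to each $W(P)$ in the chain, keeping the metric collared. Scale each piece so that $R\geq2$. Between consecutive pieces insert a cylinder $Y_G\times[0,\ell]$ with metric $dt^2+\lambda(t)^2h_G$. Here $\lambda$ passes monotonically from one scale to the other and is constant near both ends. The scalar curvature of the cylinder is
\[
\lambda^{-2}R_{h_G}-6\lambda''/\lambda-6(\lambda'/\lambda)^2,
\]
which is at least $1$ if $\ell$ is large and $\lambda$ varies slowly. Taking every $\ell\geq1$ makes the metric complete.
\end{proof}

\begin{lemma}\label{local}
Suppose that every compact subset of an open manifold $M$ lies in a compact domain that has a collared metric and connected complement. Then $M$ satisfies \emph{\ref{G}}.
\end{lemma}
\begin{proof}
Given $V$ and $r$, take such a domain containing $V$ and scale its metric so that $R\geq2$. Extend the metric over an exterior collar as a product of length $r+1$. The condition $R>1$ is open and invariant under diffeomorphisms, and the complement of the enlarged domain has no relatively compact component. By the relative form of Gromov's h-principle for open manifolds (\cite{GroH}, \cite[\S7.2]{EM}), the metric extends to $M$ with $R>1$. The closed $r$-neighborhood of $V$ stays in the enlarged domain.
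\end{proof}

\subsubsection{$\mu$-Bubbles}
For a Riemannian manifold $X$ with a smooth function $\psi$, the \emph{weighted scalar curvature} is
\[
\cR(X,\psi)=R_X-2\Delta\psi-|\nabla\psi|^2.
\]
The next proposition is a weighted, non-compact form of Gromov's separation theorem \cite{GroFour} (compare \cite{CL,Zhu}). We include the proof because the uniform bound on the displacement is essential for us.

\begin{prop}\label{separation}
Let $0<\epsilon\leq1$ and $D=4\pi/\sqrt\epsilon+1$. Let $X^m$, $2\leq m\leq7$, be a complete oriented Riemannian manifold without boundary, not necessarily connected. Let $\psi\in C^\infty(X)$, and let $U_0\subset X$ be an open set with smooth boundary. Then there are an open set $U$ with smooth, properly embedded boundary $N$, and $\psi'\in C^\infty(N)$, such that
\[
N\cup(U\triangle U_0)\subset\{\dist(\cdot,\partial U_0)\leq D\}\qquad\text{and}\qquad\cR(N,\psi')\geq\cR(X,\psi)-\epsilon\ \text{ on }N.
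\]
\end{prop}
\begin{proof}
Let $d$ be the signed distance from $\partial U_0$, negative in $U_0$ and truncated at $\pm(D+2)$. Choose a smooth $\rho$ with the same sign as $d$, with $|\rho-d|\leq1$ and $|\nabla\rho|\leq2$. By Sard's theorem, there is $a\in(\sqrt\epsilon/2,\sqrt\epsilon)$ such that $\pm\ell$ are regular values of $\rho$, where $\ell=2\pi/a$. On $\{|\rho|<\ell\}$ put $h=-a\tan(a\rho/4)$. Then
\begin{equation}\label{riccati}
h^2-2|\nabla h|\geq-a^2\geq-\epsilon.
\end{equation}
For sets $U$ of locally finite perimeter with $\{\rho\leq-\ell\}\subset U\subset\{\rho<\ell\}$, and for relatively compact $B\subset X$, define
\[
\mathcal E(U;B)=\int_{B\cap\partial^*U}e^\psi+\int_{B\cap(U\triangle U_0)}|h|\,e^\psi.
\]

\emph{Existence.} Exhaust $X$ by compact smooth domains $B_i$. Both terms of $\mathcal E$ are nonnegative and lower semicontinuous. So $\mathcal E(\cdot\,;B_i)$ has a minimizer $U_i$ among sets that agree with $U_0$ outside $B_i$. Replacing $U_i$ by $U_0$ on a fixed smooth domain bounds the energy of $U_i$ there, independently of $i$. A subsequence therefore converges in $L^1_{\mathrm{loc}}$. By the usual cut-and-paste argument, the limit $U$ minimizes $\mathcal E$ under compactly supported changes.

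\emph{Regularity.} Suppose $\rho(x_0)=\ell$. Take a bump function $0\leq\beta\leq1$ with $\beta(x_0)=1$, supported in a small ball on whose closure $\nabla\rho\neq0$. Put $w=\rho+\delta\beta$. For small $\delta>0$, the divergence of $e^\psi\nabla w/|\nabla w|$ on the ball is at most $Ce^\psi$ in absolute value, with $C$ independent of $\delta$.

The set $O=U\cap\{w>\ell\}$ lies in the support of $\beta$, and $\ell-\delta<\rho<\ell$ on $O$. By the divergence theorem, removing $O$ from $U$ raises the first term of $\mathcal E$ by at most $C\int_Oe^\psi$. It lowers the second term by $\int_O|h|e^\psi$, and $|h|>C$ on $O$ if $\delta$ is small. So $O$ is a null set, and $U$ avoids a neighborhood of $x_0$. The same argument applies to $X\setminus U$ at points where $\rho=-\ell$.

Thus $N=\partial U$ is a closed subset of $X$ contained in $\{|\rho|<\ell\}$, where $h$ is smooth. Since $m\leq7$, it is a smooth hypersurface \cite{Maggi}. The bound on the displacement follows from $\ell+1\leq D$.

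\emph{Curvature.} Let $\nu$ be the outward unit normal of $N$, and let $A$ and $H$ be its second fundamental form and mean curvature. The first variation gives $H+\partial_\nu\psi=h$. The second variation gives, for $\eta\in C_c^\infty(N)$,
\[
\int_N\big(|\nabla\eta|^2-q\eta^2\big)e^\psi\geq0,\qquad q=|A|^2+\Ric(\nu,\nu)-\nabla^2\psi(\nu,\nu)+\partial_\nu h.
\]
Hence there is a smooth $u>0$ on $N$ with $-\Delta_Nu-\langle\nabla\psi,\nabla u\rangle\geq qu$. On a compact component take the first eigenfunction, and on a non-compact one use \cite{FCS}. Set $\psi'=\psi+\log u$. Using
\begin{align*}
R_N&=R_X-2\Ric(\nu,\nu)+H^2-|A|^2,\\
\Delta_N\psi&=\Delta\psi-\nabla^2\psi(\nu,\nu)-H\partial_\nu\psi,
\end{align*}
we obtain
\begin{align*}
\cR(N,\psi')&\geq R_N-2\Delta_N\psi-|\nabla_N\psi|^2+2q\\
&=\cR(X,\psi)+|A|^2+(H+\partial_\nu\psi)^2+2\partial_\nu h.
\end{align*}
Now apply \eqref{riccati}.
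\end{proof}

Below, $H^{\mathrm{lf}}_*$ denotes locally finite homology with integer coefficients.

\begin{cor}\label{descent}
Let $X$, $\psi$, and $\epsilon$ be as in Proposition \ref{separation}, and let $u\in H^1(X;\bZ)$. There are an oriented manifold $N^{m-1}$, a proper isometric immersion $\iota:N\to X$, and $\psi'\in C^\infty(N)$ with
\[
\iota_*[N]=u\cap[X]\in H^{\mathrm{lf}}_{m-1}(X)\qquad\text{and}\qquad\cR(N,\psi')\geq\cR(X,\psi)\circ\iota-\epsilon.
\]
\end{cor}
\begin{proof}
Represent $u$ by a smooth map $\theta:X\to\bR/\bZ$ with regular value $0$. Let $\hat X\to X$ be the pullback of the covering $\bR\to\bR/\bZ$, and let $\hat\theta:\hat X\to\bR$ be the lifted map. Apply Proposition \ref{separation} in $\hat X$ to $U_0=\{\hat\theta<0\}$.

The hypersurface $\partial U_0$ projects homeomorphically onto $\theta^{-1}(0)$, which represents $u\cap[X]$. By completeness, its closed $D$-neighborhood projects properly to $X$. Therefore $N$ projects properly, and the region between $N$ and $\partial U_0$ projects to a locally finite homology between them.
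\end{proof}

\begin{prop}\label{slice}
There is a universal constant $D_0$ with the following property. Let $X$ be an oriented $4$-manifold without boundary, let $0\leq k\leq3$, and let $X\times\bT^k$ carry a complete metric. For any $u_1,u_2\in H^1(X;\bZ)$ there are an oriented surface $S$ and a proper map $\iota:S\to X\times\bT^k$ such that:
\begin{enumerate}[label=\emph{(\alph*)}]
\item the projection of $\iota$ to $X$ represents $(u_1\cup u_2)\cap[X]\in H_2^{\mathrm{lf}}(X)$;
\item if a component of $S$ contains a point whose image has distance greater than $D_0$ from $\{R<1\}$, then that component is a sphere.
\end{enumerate}
\end{prop}
\begin{proof}
Take $\epsilon=1/10$ and $D_0=2D+3$. Starting from $\psi=0$, apply Corollary \ref{descent} successively to the $k$ coordinate classes of $\bT^k$ and to $u_1,u_2$. After at most five steps we have a complete, properly immersed surface $S$ that satisfies (a) when suitably oriented. It carries a weight $\psi$ with $\cR(S,\psi)\geq R\circ\iota-1/2$.

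Let $p\in S$ be a point as in (b). Then $\cR(S,\psi)\geq1/2$ on the intrinsic ball $B(p,D_0)$. Suppose some point of $S$ has intrinsic distance exactly $D_0$ from $p$. Apply Proposition \ref{separation} in $S$ to a smooth domain $U_0$ with $B(p,D+1)\subset U_0\subset B(p,D+2)$. The resulting set $U$ contains $p$ and lies within distance $2D+2$ of $p$. So $\partial U$ is a nonempty union of circles, and on it
\[
-2\,\frac{d^2\psi'}{ds^2}-\Big(\frac{d\psi'}{ds}\Big)^2\geq\frac12-\frac1{10},
\]
where $s$ is arclength. Integrating over a circle gives a contradiction.

Hence the component $S'$ containing $p$ is compact and lies in $B(p,D_0)$. By Gauss--Bonnet,
\[
0<\int_{S'}\cR(S,\psi)=4\pi\chi(S')-\int_{S'}|\nabla\psi|^2,
\]
so $S'$ is a sphere.
\end{proof}

\section{Proofs of Main Results}\label{proofs}

We treat the products in Remark \ref{products} at the same time, so fix $0\leq k\leq3$. Condition \ref{G} and the existence of a metric pass from $M$ to $M\times\bT^k$ by taking the product with a flat torus.

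Both non-existence arguments begin in the same way. Let $M=\bigcup\Omega_j$ be a compact exhaustion, and put $E_j=M\setminus\inte\Omega_j$ and $X=M\setminus\Omega_0$. Suppose $g$ is a complete metric on $M\times\bT^k$ whose scalar curvature is uniformly positive outside a compact set. After scaling, $R\geq1$ outside that set. Choose a complete metric $g'$ on $X\times\bT^k$ that agrees with $g$ outside $\Omega_1\times\bT^k$. Since $g$ is complete, there is $j_0\geq1$ with
\begin{equation}\label{far}
\dist_{g'}\big(E_{j_0}\times\bT^k,\ \{R_{g'}<1\}\big)>D_0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{A}]
Take $K$, $Z$, and $\gamma^\pm$ from Proposition \ref{knot}. Let $W$ be the complement in $Z$ of disjoint open tubular neighborhoods of $\gamma^-$ and $\gamma^+$. View $\gamma^+$ as a circle in $\bS^4\setminus K$. Every circle in $\bS^4$ is unknotted, so the exterior of $\gamma^+$ in $\bS^4$ is diffeomorphic to $\bS^2\times D^2$. This exterior is the union of $W$ and a tubular neighborhood of $K$, and the latter is again $\bS^2\times D^2$. We thus have an embedding of $\bS^2\times D^2$ into its own interior, with complement $W$. Iterating it, we obtain
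\[
M=\bigcup_{j\geq0}\Omega_j,\qquad\Omega_j\cong\bS^2\times D^2,\qquad W_j:=\Omega_{j+1}\setminus\inte\Omega_j\cong W.
\]

The map $H_2(\Omega_j)\to H_2(\Omega_{j+1})$ is multiplication by the linking number of $K$ and $\gamma^+$, which is zero by Proposition \ref{knot}(c). So $M$ is simply connected and acyclic, and therefore contractible. Each $\Omega_j$ has a collared metric: take the product of a round sphere with a nonnegatively curved disk that is cylindrical near its boundary. By Lemma \ref{local}, $M$ satisfies \ref{G}.

Now suppose that a metric $g$ as above exists, and fix $j\geq j_0$. We have $\pi_1(W_j)=\pi_1(Z)$. By Proposition \ref{knot}(b), both boundary components of $W$ are $\pi_1$-injective. So $\pi_1(W_j)$ injects into $\pi_1(X)$. Let $X'\to X$ be the covering that corresponds to this subgroup. Then $W_j$ lifts to $X'$ and carries its whole fundamental group.

Apply van Kampen's theorem along the two boundary components $Y^\pm\cong\bS^2\times\bS^1$ of this lift. It shows that $X'\setminus\inte W_j$ has two components $Q^\pm$, with $\partial Q^\pm=Y^\pm$, and that $\pi_1(Y^\pm)\to\pi_1(Q^\pm)$ is an isomorphism. Consequently, the projection $Y^\pm\to\gamma^\pm$ extends to a map $Q^\pm\to\gamma^\pm$. This gives a smooth map $X'\to Z$ that has degree one on $W_j$ and sends everything else into $\gamma^-\cup\gamma^+$.

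Pull back the finite covering $\bT^4\to Z$. We obtain a covering $\hat X\to X$ and a smooth map
\[
F=(\theta_1,\theta_2,\theta_3,\theta_4):\hat X\to\bT^4=(\bR/\bZ)^4.
\]
The differential of $F$ has rank at most one outside a compact set $\hat W$ that lies over $W_j$. Therefore $d\theta_3\wedge d\theta_4$ is supported in $\hat W$, and
\[
\int_{\hat X}d\theta_1\wedge d\theta_2\wedge d\theta_3\wedge d\theta_4=\pm1.
\]
Apply Proposition \ref{slice} to the lift of $g'$ and the classes $[d\theta_1]$, $[d\theta_2]$. By part (a),
\[
\int_S\iota^*(d\theta_3\wedge d\theta_4)=\pm1.
\]
By part (b) and \eqref{far}, every component of $S$ that meets $\hat W\times\bT^k$ is a sphere. A product of two closed $1$-forms has integral zero over a sphere, so we have a contradiction.
\end{proof}

We now define the manifolds of Theorem \ref{B}. Given a system $\cA$, put
\[
G_j=\bZ^3\oplus A_j,\qquad\Phi_j=\mathrm{id}\oplus\varphi_j:G_{j+1}\to G_j.
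\]
Fix a spin structure on $\bT^3$. Circles with the bounding spin structure identify $A_j$ with the reduced bordism group $\tilde\Omega_1^{\mathrm{Spin}}(BA_j)$. Taking the product with $\bT^3$ gives homomorphisms
\[
c_j:A_j\to\Spin_4(BG_j),\qquad(\Phi_j)_*\,c_{j+1}=c_j\,\varphi_j.
\]
The class $c_j(a)$ maps to $[\bT^3]\times a$ in $H_4(BG_j)$, and to zero in $\Spin_4(\mathrm{pt})$.

For each $j\geq0$, choose a $\Phi_j$-block $P_j$ with $[P_j]=c_j(a_j)$, and add a copy of $\bS^2\times\bS^2$ to it. Make these choices once and for all, as a function of $\Phi_j$ and $a_j$. Let $P_{-1}$ be $\bS^4$, regarded as a block for the homomorphism $G_0\to0$. Define $M(\cA)$ to be the chain of $P_{-1},P_0,P_1,\dots$, and put
\[
W_j=W(P_j),\qquad\Omega_j=D^4\cup W_{-1}\cup\dots\cup W_{j-1},\qquad Y_j=\partial\Omega_j.
\]
By Lemma \ref{sharp}, $M(\cA)\cong M(\cA)^\sharp$. By Lemma \ref{blocks}(a), $\pi_1(E_j)=G_j$, and the inclusion $E_{j+1}\subset E_j$ induces $\Phi_j$.

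\begin{prop}\label{necessary}
If $M(\cA)\times\bT^k$ has a complete metric whose scalar curvature is uniformly positive outside a compact set, then $\cA$ is solvable.
\end{prop}
\begin{proof}
Let $u_1,u_2,u_3\in H^1(E_0;\bZ)$ be the coordinate classes of the summand $\bZ^3\subset G_0$. Regard each $\alpha\in\mathrm{Hom}(A_j,\bZ)$ as a class in $H^1(E_j;\bZ)$. Its restriction to $E_{j+1}$ is $\alpha\circ\varphi_j$.

Represent $(u_1,u_2)$ by a smooth map $E_0\to\bT^2$. Since $\bT^2$ is aspherical, we may assume that near each $Y_j$ this map factors through the core graph of $H_{G_j}$. The preimage of a generic point is then a union of closed surfaces $\Sigma_j\subset\inte W_j$, and it represents $(u_1\cup u_2)\cap[X]$. The map extends from $W_j$ to $P_j$, with one-dimensional image on the two handlebodies. Hence
\begin{equation}\label{pairing}
\langle u_3\cup\alpha,[\Sigma_j]\rangle=\langle u_1\cup u_2\cup u_3\cup\alpha,[P_j]\rangle=\alpha(a_j).
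\end{equation}

Let $S$ be the surface given by Proposition \ref{slice} for $g'$, $u_1$, and $u_2$. Triangulate it and project it to $X$. There is a locally finite singular $3$-chain $B$ in $X$ with
\[
\partial B=S-\sum_{i\geq0}\Sigma_i.
\]
By \eqref{far}, every component of $S$ that meets $E_{j_0}$ is a sphere. For $j\geq j_0$, let $S^j$ be the sum of the components of $S$ that lie in $E_j$. Let $B^j$ be the part of $B$ consisting of simplices that lie in $E_j$. Define
\begin{equation}\label{zj}
z_j=\sum_{i\geq j}\Sigma_i-S^j+\partial B^j=-\sum_{i<j}\Sigma_i+(S-S^j)-\partial(B-B^j).
\end{equation}

The first expression shows that $z_j$ is a locally finite cycle in $E_j$. We claim that it is a finite cycle. Any component of $S-S^j$ or simplex of $B-B^j$ that meets $E_j$ must meet the compact set $Y_j$. There are finitely many of these, and the components in question are spheres. So only finitely many simplices in the second expression meet $E_j$, which proves the claim.

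We may therefore define $x_j\in A_j$ by
\[
\alpha(x_j)=\langle u_3\cup\alpha,[z_j]\rangle\qquad\text{for all }\alpha\in\mathrm{Hom}(A_j,\bZ).
\]
By \eqref{zj},
\[
z_j-z_{j+1}=\Sigma_j-(S^j-S^{j+1})+\partial(B^j-B^{j+1}).
\]
Here $S^j-S^{j+1}$ is a finite sum of spheres in $E_j$, and $B^j-B^{j+1}$ is a finite chain in $E_j$, because all of their constituents meet $W_j$. The class $u_3\cup\alpha$ vanishes on spheres. So \eqref{pairing} gives $x_j-\varphi_j(x_{j+1})=a_j$ for all $j\geq j_0$. For $j<j_0$, define $x_j$ by \eqref{system} and descending induction.
\end{proof}

\begin{prop}\label{sufficient}
If $\cA$ is solvable, then $M(\cA)$ has a complete metric with $R\geq1$.
\end{prop}
\begin{proof}
Let $(x_j)$ solve \eqref{system}. By Lemma \ref{blocks}(b), there are $\mathrm{id}_{G_j}$-blocks $Q_j^\pm$ with $[Q_j^\pm]=\pm c_j(x_j)$, and $\Phi_j$-blocks $P_j^0$ with $[P_j^0]=0$. By Lemma \ref{blocks}(a),
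\[
[Q_j^+\circ P_j^0\circ Q_{j+1}^-]=c_j(x_j)-c_j(\varphi_j(x_{j+1}))=c_j(a_j)=[P_j].
\]
Lemma \ref{blocks}(c) and \eqref{rule} now show that $M(\cA)\cong N^\sharp$, where $N$ is the chain of
\[
P_{-1},\quad Q_0^+\circ P_0^0\circ Q_1^-,\quad Q_1^+\circ P_1^0\circ Q_2^-,\quad\dots.
\]
Cutting $N$ at different places, we see that it is also the chain of
\[
P_{-1}\circ Q_0^+,\quad P_0^0,\quad Q_1^-\circ Q_1^+,\quad P_1^0,\quad Q_2^-\circ Q_2^+,\quad\dots.
\]
Every block in this list has class zero, so it is stably equivalent to a block from Lemma \ref{zero}. Apply \eqref{rule} once more, and then the second claim of that lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Part (i) holds by construction. Part (iii) follows from Propositions \ref{necessary} and \ref{sufficient}.

For (ii), observe that $\Omega_j=D^4\cup W(P_{-1}\circ\dots\circ P_{j-1})$. The composite block is simply connected, and its class in $\Spin_4(\mathrm{pt})$ is zero. By Lemmas \ref{blocks}(c) and \ref{zero}, the connected sum of $\Omega_j$ with $m$ copies of $\bS^2\times\bS^2$ has a collared metric for some $m$. The set $E_j$ contains infinitely many punctured $\bS^2\times\bS^2$ summands. Join $m$ of them to $\Omega_j$ by thin tubes. The result is a compact domain that contains $\Omega_j$, has connected complement, and is diffeomorphic to that connected sum. Now Lemma \ref{local} applies.
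\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Give the set of trees the topology of pointwise convergence, and consider the manifolds $M_T=M(\cA_T)$ with their exhaustions. By Lemma \ref{trees} and Theorem \ref{B}(i), the set of trees $T$ for which $M_T$ satisfies a given finitary condition is open and closed. So the set of trees for which $M_T$ satisfies a given Borel condition is a Borel set.

By Lemma \ref{trees} and Theorem \ref{B}(iii), $M_T$ has a complete metric of uniformly positive scalar curvature exactly when $T$ has a branch. The set of trees with a branch is complete analytic, and in particular is not Borel \cite[Theorem 27.1]{Kechris}.
\end{proof}

\end{document}
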